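\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\MI}{MI_{\PP^3}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}

\title[Singularity of the moduli space of instanton bundles]{Singularity of the Moduli Space of Instanton Bundles $\MI(k)$ for every $k\ge 11$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The self-dual Yang--Mills fields on $S^4$ were classified in [ADHM] by means of vector bundles on $\PP^3=\PP^3(\C)$. Forgetting the reality conditions, one obtains the mathematical instanton bundles of charge $k$, that is, the cohomology bundles of monads
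$$\OO(-1)^k\longrightarrow\OO^{2k+2}\longrightarrow\OO(1)^k .$$
They are exactly the stable rank $2$ bundles $E$ with $c_1=0$, $c_2=k$ and $H^1(E(-2))=0$. The tangent space at $E$ to their moduli space $\MI(k)$ has dimension $8k-3+h^2(S^2E)$.

A conjecture from the 1970s (see [CTT, \S1]) predicts that $\MI(k)$ is regular of dimension $8k-3$. It was proved for $k\le4$ in [H], [ES], [LeP], and for $k=5$ by Katsylo and Ottaviani [KO]; another proof is in [CTT]. For arbitrary $k$, regularity holds at the bundles with $H^0(E(1))\ne0$ [NT]. Jardim and Verbitsky [JV, Theorem 8.6] assert it at all points and for all $k$. We show that, on the contrary, it fails in every charge from $11$ on.

\begin{theorem}\label{main}
For every $k\ge11$ the moduli space $\MI(k)$ is singular. More precisely, it contains a bundle $E$ with $H^2(S^2E)\neq0$ which is a singular point even of the reduced variety $\MI(k)_{\rm red}$.
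\end{theorem}

Thus the conjecture and the quoted theorem of [JV] are false. Our monad for $k=11$ and the corresponding functional on $H^2(S^2E)$ have small integer coefficients, and \S2 verifies them by hand. Singular points of the \emph{closure} of $\MI(5)$ in the Maruyama scheme were found earlier in [AO].

We do not decide the five remaining cases $6\le k\le10$. For the first two we have a partial result. Let $W(E)\subset\PP^{3*}$ be the variety of unstable planes, that is, of planes on which $E$ has a nonzero section.

\begin{theorem}\label{small}
If $k\le7$ and $E\in\MI(k)$ has $H^2(S^2E)\ne0$, then $W(E)$ is nonempty and $\dim W(E)\ge7-k$. Hence $\MI(6)$ is regular of dimension $45$ wherever $W(E)$ is finite, and $\MI(7)$ is regular of dimension $53$ wherever $W(E)$ is empty.
\end{theorem}

The description of $H^2(S^2E)$ that we use, and its link with unstable planes, come from [KO]. The chain of blocks in \S2 is modelled on the discrete Nahm equations of Braam and Austin [BA], closed up into a cycle of length four. Raising the charge by adding lines and then deforming is a known device (see [JMT]); here it has to be done so that an obstruction survives.

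In \S1 we recall the description of $\MI(k)$ by monads and give a criterion for singularity. The explicit computations are in \S2. Theorem \ref{main} is proved in \S3 and Theorem \ref{small} in \S4.

\section{An invariant theoretical description of $\MI(k)$}

Let $V=\C^4$, with coordinates $x_0,x_1,y_0,y_1$, and let $U$ be a vector space of dimension $k$. We compute in the algebra $S^\bullet V^*\otimes\wedge^\bullet U$. So the coordinates commute with everything, and \emph{elements of $U$ anticommute}. Set
$$\cR_1=V^*\otimes U,\qquad \cR_2=S^2V^*\otimes\wedge^2U .$$
Elements of $\cR_1$, called forms, are bilinear functions on $V\times U^*$. For a collection $A=(F_1,G_1,\dots,F_{k+1},G_{k+1})$ of forms put
$$\gamma(A)=\sum F_\nu G_\nu\in\cR_2 .$$
The collection is a map $U^*\otimes\OO(-1)\to\OO^{2k+2}$. Together with its transpose for the standard symplectic form, it is a monad if and only if
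\begin{itemize}
\item[$(E_1)$] the forms of $A$ have no common zero $(o,h)$ with $0\ne o\in V$, $0\ne h\in U^*$;
\item[$(E_2)$] $\gamma(A)=0$.
\end{itemize}
Condition $(E_1)$ is open. Let $I$ be the scheme defined by $(E_1)$ and $(E_2)$. We use the following standard facts ([BH], [KO, \S1], [CTT, \S2]).

Taking the cohomology bundle defines a morphism $\pi:I\to\MI(k)$. It is a principal bundle with group $(\mathrm{GL}_k\times\mathrm{Sp}_{2k+2})/\{\pm1\}$, and in particular it is smooth. The forms of any $A\in I$ are linearly independent. If $E=\pi(A)$, then $H^2(S^2E)$ is the cokernel of $d\gamma|_A$, so that
\begin{equation}\label{h2}
H^2(S^2E)^*\simeq\{S\in\cR_2^*\mid S(F_\nu\cR_1)=S(G_\nu\cR_1)=0\text{ for all }\nu\}.
\end{equation}
We call such a functional $S$ an \emph{obstruction} for $A$.

\begin{lemma}\label{crit}
Let $S$ be an obstruction for $A\in I$. Let $A'=(F'_\nu,G'_\nu)$ and $A''=(F''_\nu,G''_\nu)$ be the velocities at $A$ of two holomorphic arcs in $I$. If
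$$S\Big(\sum (F'_\nu G''_\nu+F''_\nu G'_\nu)\Big)\ne0,$$
then $\pi(A)$ is a singular point of $\MI(k)_{\rm red}$, and hence of $\MI(k)$.
\end{lemma}

\begin{proof}
An arc $A+tB+t^2C+\cdots$ in $I$ satisfies $\gamma(B)+d\gamma|_A(C)=0$, so $S(\gamma(B))=0$. If $I_{\rm red}$ were regular at $A$, then $A'+A''$ would also be the velocity of an arc. Then $S$ would vanish on $\gamma(A'+A'')-\gamma(A')-\gamma(A'')$, contrary to the assumption. Since $\pi$ is smooth, the lemma follows.
\end{proof}

\section{Algebraic lemmas}

A bold letter denotes a pair of elements of $U$, as in $\ba=(a,a')$. For a triple of numbers $\tau=(\lambda,\mu,\nu)$ let $R_\tau(\ba,\bb)$ be the quadruple of forms
$$\big(x_0a-y_0b,\ \ x_1a-y_0b'-\lambda y_1b,\ \ x_0a'-y_0b'-\mu y_1b,\ \ x_1a'-\nu y_1b'\big),$$
and let
$$\theta_\tau(\ba,\bb)=x_0y_0\,a'b'-(x_1y_0-\lambda x_0y_1)\,ab'-(x_1y_0-\nu x_0y_1)\,a'b-\mu x_1y_1\,ab .$$
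Note that
\begin{equation}\label{alt}
\theta_{(\lambda,\mu,\nu)}(\ba,\bb)=-\theta_{(\nu,\mu,\lambda)}(\bb,\ba).
\end{equation}
For two quadruples set $\langle F,G\rangle=F_1G_4-F_2G_3+F_3G_2-F_4G_1$. If $\lambda\neq\mu$, put
$$\tau^*=(\lambda^*,\mu^*,\nu^*)=\Big(\frac{\lambda\nu}{\lambda-\mu},\ \frac{\mu\nu}{\lambda-\mu},\ \lambda-\mu\Big).$$

\begin{lemma}\label{link}
For any pairs $\ba,\bb,\bc,\bg$ we have
$$\langle R_\tau(\ba,\bb),R_{\tau^*}(\bc,\bg)\rangle=\theta_\tau(\bb,\bc)+\theta_{\tau^*}(\bg,\ba).$$
\end{lemma}

\begin{proof}
On the left, the terms quadratic in $x$ are $x_0x_1(ac'-ac'+a'c-a'c)=0$. The terms quadratic in $y$ are
$$(\nu^*-\lambda+\mu)\,y_0y_1\,bg'+(\lambda^*-\mu^*-\nu)\,y_0y_1\,b'g+(\mu\lambda^*-\lambda\mu^*)\,y_1^2\,bg=0 .$$
The mixed terms are those on the right.
\end{proof}

Until the end of \S3 let $k=11+d$ with $d\ge0$. Name a basis of $U$ as follows:
$$a,a',b,b',c,c',\qquad u,u',v,v',w,\qquad e_1,\dots,e_d .$$
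Let $U_0$ be the span of $u,u',v,v',w$, let $D$ be the span of the $e_s$, and let $U_1=U_0\oplus D$. Let $X$ be the span of $x_0,x_1$ and $Y$ the span of $y_0,y_1$. Products of subspaces denote spans of products. Put
$$\bff=3\bu+\bv,\qquad \bg=\bu+3\bv .$$
For $t$ near $1$ consider the triples
$$\tau_1=(t,\,1+t^{-1},\,t^{-1}),\qquad \tau_2=(-1,\,-1-t,\,-1),$$
$$\tau_3=\tau_2^*=(t^{-1},\,1+t^{-1},\,t),\qquad \tau_4=\tau_1^*,$$
and the four blocks
$$R^1=R_{\tau_1}(\bff,\ba),\quad R^2=R_{\tau_2}(\ba,\bb),\quad R^3=R_{\tau_3}(\bb,\bc),\quad R^4=R_{\tau_4}(\bc,\bg).$$
Given $P\in(XU_1)^{4+d}$ and $Q\in(YU_1)^{4+d}$, the expression
$$\langle R^2,R^3\rangle+\langle R^1,R^4\rangle-4\sum P_\nu Q_\nu$$
is a sum of $k+1$ products of two forms. Let $A(t,P,Q)$ be the collection of their factors, with the numerical coefficients absorbed into the second factors. By \eqref{alt} we have $\theta_{\tau_2}(\bb,\bb)=0$ and $\theta_{\tau_3}(\bc,\ba)=-\theta_{\tau_1}(\ba,\bc)$. So Lemma \ref{link} gives
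\begin{equation}\label{gam}
\gamma(A(t,P,Q))=\theta_{\tau_4}(\bg,\bff)-4\sum P_\nu Q_\nu .
\end{equation}

The parameter $t$ will move only at the very end of \S3. Until then $t=1$, so that
$$\tau_1=\tau_3=(1,2,1),\qquad\tau_2=\tau_4=(-1,-2,-1),$$
and
\begin{equation}\label{th}
\theta_{\tau_4}(\bg,\bff)=8\theta_{\tau_4}(\bv,\bu)=8\big(x_0y_0\,v'u'+(x_1y_0+x_0y_1)(u'v-v'u)-2x_1y_1\,uv\big).
\end{equation}

Let $\cA_0$ be the span of the following forms $\alpha_i$, and $\cB_0$ the span of the $\beta_i$:
\begin{align*}
\alpha_1&=x_1u', & \beta_1&=y_1v',\\
\alpha_2&=x_0v'-x_1(u-v), & \beta_2&=y_0u'+y_1(u-v),\\
\alpha_3&=x_0u'-x_1(u+v), & \beta_3&=y_0v'-y_1(u+v),\\
\alpha_4&=x_0u, & \beta_4&=y_0v,\\
\alpha_5&=x_0v-2x_1w, & \beta_5&=y_0u-2y_1w,\\
\alpha_6&=x_0w, & \beta_6&=y_0w .
\end{align*}
Set $\cA=\cA_0\oplus XD$ and $\cB=\cB_0\oplus YD$. We single out eight forms:
\begin{align*}
p_1&=\alpha_1-\alpha_6=x_1u'-x_0w,\\
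p_2&=\alpha_2-\alpha_5-3\alpha_6=x_0(v'-v-3w)+x_1(v-u+2w),\\
p_3&=\alpha_3+\alpha_5+\alpha_6=x_0(u'+v+w)-x_1(u+v+2w),\\
p_4&=\alpha_4-\alpha_6=x_0(u-w),\\
q_1&=4\beta_4+4\beta_6=4y_0(v+w),\\
q_2&=\beta_2-\beta_3+2\beta_5=y_0(u'-v'+2u)+y_1(2u-4w),\\
q_3&=-\beta_2-\beta_3-2\beta_4-4\beta_6=-y_0(u'+v'+2v+4w)+2y_1v,\\
q_4&=4\beta_1+2\beta_3-2\beta_4+2\beta_5-8\beta_6\\
&=y_0(2v'+2u-2v-8w)+y_1(4v'-2u-2v-4w).
\end{align*}

\begin{lemma}\label{cap}
$4(p_1q_1+p_2q_2+p_3q_3+p_4q_4)=\theta_{\tau_4}(\bg,\bff)$.
\end{lemma}

\begin{proof}
We list the coefficients of $\sum p_iq_i$, with one bracket for each contributing $i$:
\begin{align*}
x_1y_1:\quad&[-2uv-4vw]+[-2uv+4vw]=-4uv,\\
x_1y_0:\quad&[4u'(v+w)]+[(v'-u')(v-u+2w)-2uv-4uw]\\
&+[-(u'+v')(u+v+2w)+2uv+4uw]=2u'v-2v'u,\\
x_0y_1:\quad&[v'(2u-4w)+2uv+6uw+4vw]+[2u'v-2vw]\\
&+[-4v'(u-w)-2uv-6uw-2vw]=2u'v-2v'u,\\
x_0y_0:\quad&[4vw]+[v'u'+2v'u+(u'-v')(v+3w)+2uv+6uw]\\
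&+[v'u'-u'(v+3w)+v'(v+w)-2vw]\\
&+[-2v'(u-w)-2uv-6uw-2vw]=2v'u'.
\end{align*}
Now compare with \eqref{th}.
\end{proof}

When we discuss zeros of forms, $u,v,\dots$ stand for the coordinates of a vector $h$, so they are numbers. We write $x=(x_0,x_1)$ and $y=(y_0,y_1)$.

\begin{lemma}\label{zeros}
Each of the following systems, in which $1\le i\le4$, has only the trivial solution $h\in U_0^*$:
\begin{enumerate}
\item $p_i=q_i=0$, for fixed $x\ne0$ and $y\ne0$;
\item $p_i=f=f'=0$, for fixed $x\ne0$;
\item $q_i=g=g'=0$, for fixed $y\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x=(0,1)$ the equations $p_i=0$ say that
\begin{equation}\label{inf}
u=u'=0,\qquad v=-2w .
\end{equation}
For $x=(1,r)$ they give $w=u=ru'$ and $(1+r-3r^2)u'=(r-1)v$, and they determine $v'$. So the solutions are the multiples of the vector $h(r)$ with
\begin{equation}\label{fin}
u=w=r^2-r,\quad u'=r-1,\quad v=1+r-3r^2,\quad v'=1-3r+2r^3 .
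\end{equation}
For $y=(0,1)$ the equations $q_i=0$ say that
\begin{equation}\label{yinf}
v=0,\qquad u=v'=2w .
\end{equation}

(1) No nonzero vector satisfies \eqref{yinf} together with \eqref{inf}. No $h(r)$ satisfies \eqref{yinf}, since $r^2-r$ and $1+r-3r^2$ have no common root. So let $y_0\ne0$. Then $v=-w$. In case \eqref{inf} we get $v=w=0$, and $q_2=0$ gives $v'=0$. In case \eqref{fin} we have $u=w=-v$, whence $q_2-q_3=2y_0(u'+2u)$. But on $h(r)$ the functions $v+w=1-2r^2$ and $u'+2u=(r-1)(2r+1)$ have no common root.

(2) In case \eqref{inf} we have $f=v$ and $f'=v'$. On $h(r)$ we have $f=1-2r$ and $f'=2r^3-2$, which have no common root.

(3) Here $u=-3v$ and $u'=-3v'$. If $y_0=0$, use \eqref{yinf}. If $y=(1,r)$, then $q_1=q_3=0$ gives $w=-v$ and $v'=-(1+r)v$. Then $q_2=2(r-1)v$ and $q_4=(-4r^2+2r-2)v$, so $v=0$.
\end{proof}

\begin{corollary}\label{eleven}
For $d=0$ the collection $A_{11}=A(1,p,q)$ belongs to $I$.
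\end{corollary}

\begin{proof}
Condition $(E_2)$ follows from \eqref{gam} and Lemma \ref{cap}.

For $(E_1)$, suppose that a block $R_\tau(\ba,\bb)$ with $\tau=\pm(1,2,1)$ vanishes. Then all $x_ia,x_ia'$ are zero if and only if all $y_jb,y_jb'$ are zero. Now take a common zero of the forms of $A_{11}$ with $(x,y)\neq0$. If $y=0$, then $R^1$ gives $\bff=0$. If $x=0$, then $R^4$ gives $\bg=0$. So in every case Lemma \ref{zeros} shows that $u,u',v,v',w$ vanish. If $y\ne0$, the blocks $R^1,R^2,R^3$ give successively $\ba=\bb=\bc=0$. If $x\ne0$, the blocks $R^4,R^3,R^2$ give $\bc=\bb=\ba=0$.
\end{proof}

We now define a functional $S$ on $\cR_2$. The ring $C=\C[\xi,\eta]/(\xi^2+\eta^2)$ has the basis $\xi^j,\xi^j\eta$ $(j\ge0)$. To $z\in U_1$ we attach a functional $\Lambda_z$ on $C$, linear in $z$. On the chosen bases its only nonzero values are
$$\Lambda_{u'}(\eta)=\Lambda_{v'}(\xi)=2,\qquad \Lambda_v(\xi^2)=-1,$$
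$$\Lambda_u(\xi^2)=\Lambda_u(\xi\eta)=\Lambda_v(\xi\eta)=\Lambda_w(\xi^2\eta)=1 .$$
In particular $\Lambda_z=0$ for $z\in D$. For an expression $m$ linear in $a,a',b,b',c,c'$, let $\overline m\in C$ be the result of the substitution
$$x_0,y_0,a,b,c\mapsto1,\qquad x_1\mapsto\xi,\qquad y_1\mapsto\eta,\qquad a',c'\mapsto\xi-\eta,\qquad b'\mapsto\xi+\eta .$$
If $z\in U_1$ and $m$ is one of $x_ix_ja$, $x_ix_ja'$, $x_iy_jb$, $x_iy_jb'$, $y_iy_jc$, $y_iy_jc'$, put
$$S(zm)=\Lambda_z(\overline m).$$
Put also
\begin{equation}\label{vals}
\begin{gathered}
S(x_0y_1aa')=S(x_1y_0aa')=-2,\qquad S(x_0y_1cc')=S(x_1y_0cc')=2,\\
S(y_0y_1ab')=S(y_0y_1a'b)=S(y_1^2ab)=2,\qquad S(y_0^2a'b')=4,\\
S(x_0x_1bc')=2,\qquad S(x_0x_1b'c)=S(x_1^2bc)=-2,\qquad S(x_0^2b'c')=4 .
\end{gathered}
\end{equation}
On the rest of the monomial basis of $\cR_2$ let $S$ be zero.

\begin{lemma}\label{obs}
We have $S(F\cR_1)=0$ whenever $F$ lies in $\cA$, in $\cB$, or in one of the four blocks. Hence $S$ is an obstruction for every $A(1,P,Q)\in I$ with $P\in\cA^{4+d}$ and $Q\in\cB^{4+d}$.
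\end{lemma}

\begin{proof}
Write $X\ba=Xa+Xa'$, and so on. The space $\cR_1$ is the direct sum of
$$T_1=XU_1+Y\ba,\quad T_2=X\ba+Y\bb,\quad T_3=X\bb+Y\bc,\quad T_4=X\bc+YU_1,$$
and the forms of $R^i$ lie in $T_i$. By definition, $S$ vanishes on $T_iT_j$ unless $\{i,j\}$ is $\{1,2\}$ or $\{3,4\}$.

Every form $F$ of $R^2$ has $\overline F=0$, so $S(XU_1\cdot F)=0$. The values \eqref{vals} give $S(Y\ba\cdot F)=0$. Thus $S(F\cR_1)=0$. In the same way, every form $F$ of $R^3$ satisfies $\overline F=0$ and $S(X\bc\cdot F)=0$, so $S(F\cR_1)=0$.

Modulo $R^2$ the space $T_2$ is spanned by $X\ba$, and modulo $R^3$ the space $T_3$ is spanned by $Y\bc$. So it suffices to test $R^1$ and $\cA$ against $X\ba$, and $R^4$ and $\cB$ against $Y\bc$. The following tables give $S(FG)$, where $F$ labels the column and $G$ the row.
{\footnotesize\setlength{\arraycolsep}{2.5pt}
$$\begin{array}{c|cccccccccc|cccc}
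&x_0u&x_1u&x_0v&x_1v&x_0u'&x_1u'&x_0v'&x_1v'&x_0w&x_1w&y_0a&y_1a&y_0a'&y_1a'\\ \hline
x_0a&0&0&0&0&0&0&0&2&0&0&0&0&0&2\\
x_1a&0&1&0&-1&0&0&2&0&0&0&0&0&2&0\\
x_0a'&0&0&0&-2&-2&0&2&0&0&0&0&-2&0&0\\
x_1a'&0&0&-2&0&0&0&0&0&0&-1&-2&0&0&0
\end{array}$$
$$\begin{array}{c|cccccccccc|cccc}
&y_0u&y_1u&y_0v&y_1v&y_0u'&y_1u'&y_0v'&y_1v'&y_0w&y_1w&x_0c&x_1c&x_0c'&x_1c'\\ \hline
y_0c&0&0&0&0&0&2&0&0&0&0&0&0&0&-2\\
y_1c&0&-1&0&1&2&0&0&0&0&0&0&0&-2&0\\
y_0c'&0&2&0&0&-2&0&2&0&0&0&0&2&0&0\\
y_1c'&2&0&0&0&0&0&0&0&0&1&2&0&0&0
\end{array}$$}
The six $\alpha_i$ and the four forms of $R^1$ are linear relations among the columns of the first table. The six $\beta_i$ and the four forms of $R^4$ are linear relations among the columns of the second. For $XD$ and $YD$ there is nothing to check.
\end{proof}

By \eqref{h2}, Corollary \ref{eleven} and Lemma \ref{obs}, the instanton bundle $E=\pi(A_{11})$ of charge $11$ has $H^2(S^2E)\ne0$.

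\section{The proof of Theorem 0.1}

For $1\le s\le d$ choose points $(\kappa_s,\kappa'_s)\in\C^2$, with the $\kappa_s$ pairwise distinct and the $\kappa'_s$ pairwise distinct. Put
$$\ell_s=x_1-\kappa_sx_0,\qquad \ell'_s=y_1-\kappa'_sy_0,\qquad p_{4+s}=\ell_se_s,\qquad q_{4+s}=\ell'_se_s .$$
The lines $L_s=\{\ell_s=\ell'_s=0\}$ are disjoint. Since $p_{4+s}q_{4+s}=0$, the collection $A(1,p,q)$ satisfies $(E_2)$. It violates $(E_1)$ exactly along these lines. We shall deform it with the help of the map
$$\Pi:(XU_1)^{4+d}\times(YU_1)^{4+d}\to XY\wedge^2U_1,\qquad (P,Q)\mapsto\sum P_\nu Q_\nu .$$

\begin{lemma}\label{sub}
The map $\Pi$ is a submersion at $(p,q)$.
\end{lemma}

\begin{proof}
Let $T$ be a functional on $XY\wedge^2U_1$ which vanishes on all $p_\nu\cdot YU_1$ and $XU_1\cdot q_\nu$. We must show that $T=0$. Put $e_0=u-w$ and $\ell_0=x_0$, so that $p_4=\ell_0e_0$.

By \eqref{fin}, the span of $u,u',v+2w,v'$ has a basis $z_0,\dots,z_3$ with $z_j(h(r))=r^j$. Together with $e_0$, which vanishes on every $h(r)$, it is a basis of $U_0$. The coefficients of $x_1$ in $p_1,p_2,p_3$ span the same space as $z_0,z_1,z_2$. Since the $p_i$ vanish at $x=(1,r)$, $h=h(r)$, it follows that $x_1z_j-x_0z_{j+1}$ is a combination of $p_1,\dots,p_4$ for $j=0,1,2$. Therefore, for fixed $m\in Y$, the number $T(x_im\,z_jz_l)$ depends only on $i+j+l$. It is also skew in $j$ and $l$, so it is zero.

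For $s\neq s'$ we have $T(XYe_se_{s'})=0$, because $\ell_s$ and $\ell_{s'}$ span $X$.

Finally fix $s$ with $0\le s\le d$, and let $x^s\ne0$ be a zero of $\ell_s$. For $m\in Y$ the functional $F\mapsto T(F\cdot me_s)$ on $XU_0$ kills $\ell_sU_0$ and $p_1,\dots,p_4$. So it is evaluation at $(x^s,h)$, where $h$ solves $p_1=\dots=p_4=0$ at $x^s$. If $s=0$, we also have $e_0(h)=0$. By \eqref{inf} and \eqref{fin}, $h$ lies on a line $\C h^s$ which does not depend on $m$. Hence there is $y^s\in\C^2$ with
$$T(\ell m\,ze_s)=\ell(x^s)\,m(y^s)\,z(h^s)\qquad(\ell\in X,\ m\in Y,\ z\in U_0).$$
From $T(q_i\cdot Xe_s)=0$ we see that $q_1,\dots,q_4$ vanish at $(y^s,h^s)$. Lemma \ref{zeros}(1) gives $y^s=0$. Thus $T=0$.
\end{proof}

\begin{lemma}\label{arc}
Suppose that all $(\kappa_s,\kappa'_s)$ are sufficiently close to $(0,-1)$. Then there is a holomorphic arc $(P(\varepsilon),Q(\varepsilon))$ in $\cA^{4+d}\times\cB^{4+d}$, starting at $(p,q)$, such that $A(1,P(\varepsilon),Q(\varepsilon))\in I$ for all small $\varepsilon\ne0$.
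\end{lemma}

\begin{proof}
For $d=0$ take the constant arc. Let $d>0$.

\medskip\noindent\textbf{I.} We show that the restricted map $\Pi:\cA^{4+d}\times\cB^{4+d}\to\cA\cB$ is a submersion at $(p,q)$. The image of its differential is $J=\sum(p_\nu\cB+\cA q_\nu)$.

Let $\overline\cA$ be the quotient of $\cA_0$ by $p_1,\dots,p_4$, and $\overline\cB$ the quotient of $\cB_0$ by $q_1,\dots,q_4$. They have the bases $\alpha_5,\alpha_6$ and $\beta_5,\beta_6$, and in them
\begin{gather*}
\alpha_1=\alpha_4=\alpha_6,\qquad \alpha_2=\alpha_5+3\alpha_6,\qquad \alpha_3=-\alpha_5-\alpha_6,\\
\beta_1=2\beta_6-\beta_5,\qquad \beta_2=-\beta_5-\beta_6,\qquad \beta_3=\beta_5-\beta_6,\qquad \beta_4=-\beta_6 .
\end{gather*}
In $\cR_2$ we have
\begin{gather*}
\alpha_6\beta_6=0,\qquad \alpha_4\beta_6+\alpha_6\beta_5=0,\qquad \alpha_6\beta_4+\alpha_5\beta_6=0,\\
2\alpha_2\beta_6+2\alpha_6\beta_3+\alpha_4\beta_4+\alpha_4\beta_5-\alpha_5\beta_4+\alpha_5\beta_5=0 .
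\end{gather*}
These equalities show in turn that $\alpha_6\beta_6$, $\alpha_6\beta_5$, $\alpha_5\beta_6$, $\alpha_5\beta_5$ lie in $J$. So $\cA_0\cB_0\subset J$. Also $XYe_se_{s'}\subset J$ for $s\ne s'$, because $\ell_s$ and $\ell_{s'}$ span $X$.

It remains to treat $\cA_0\cdot Ye_s+Xe_s\cdot\cB_0$. Modulo $J$, this space is the image of the map
$$\varphi_s:\overline\cA\oplus\overline\cB\to\cA\cB/J,\qquad(\alpha,\beta)\mapsto\alpha\cdot y_0e_s+x_0e_s\cdot\beta .$$
Suppose we have an identity $y_0\alpha+y_1\alpha'=x_0\beta+x_1\beta'$ with $\alpha,\alpha'\in\cA_0$ and $\beta,\beta'\in\cB_0$. Multiplying it by $e_s$, we see that $\varphi_s$ kills the vector $(\alpha+\kappa'_s\alpha',\ \beta+\kappa_s\beta')$. Here are five such identities. On the right are their vectors for $(\kappa_s,\kappa'_s)=(0,-1)$, in the basis $\alpha_5,\alpha_6,\beta_5,\beta_6$.
$$\begin{array}{lll}
Z_1:&y_0\alpha_6=x_0\beta_6,&(0,1,0,1),\\
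Z_2:&y_0\alpha_4-2y_1\alpha_6=x_0\beta_5,&(0,3,1,0),\\
Z_3:&y_0\alpha_5=x_0\beta_4-2x_1\beta_6,&(1,0,0,-1),\\
Z_4:&y_0\alpha_3+y_1(\alpha_4-\alpha_5)=x_0\beta_2-x_1(\beta_4+\beta_5),&(0,-2,-1,-1),\\
Z_5:&y_0\alpha_2-y_1(\alpha_4+\alpha_5)=x_0\beta_3+x_1(\beta_4-\beta_5),&(2,4,1,-1).
\end{array}$$
The first four vectors are independent, and they remain so near $(0,-1)$. Hence $\varphi_s=0$, and $J=\cA\cB$.

\medskip\noindent\textbf{II.} We choose the direction of the arc. Subtract from $Z_5$ the unique combination of $Z_1,\dots,Z_4$ which has the same vector. The result is an identity
\begin{equation}\label{dir}
y_0\sum_{i=1}^4\sigma'_{si}p_i+\ell'_s\alpha^s=x_0\sum_{i=1}^4\sigma_{si}q_i+\ell_s\beta^s
\end{equation}
with $\alpha^s\in\cA_0$ and $\beta^s\in\cB_0$. The vectors $\sigma_s,\sigma'_s\in\C^4$ depend continuously on $(\kappa_s,\kappa'_s)$. At $(0,-1)$ the identity is $Z_5-Z_1-Z_2-2Z_3$, which reads
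$$y_0p_2+(y_0+y_1)(2\alpha_6-\alpha_4-\alpha_5)=-\tfrac14x_0(3q_1+2q_2+2q_3)+x_1(\beta_4-\beta_5+4\beta_6).$$
So there $\sigma_s=-\frac14(3,2,2,0)$ and $\sigma'_s=(0,1,0,0)$.

\medskip\noindent\textbf{Claim.} \emph{Neither of the following systems, in which $1\le i\le4$, has a solution $h\in U_0^*$:}
\begin{align*}
p_i=\sigma_{si},\quad f=f'=0&\qquad\text{at }x=(1,\kappa_s);\\
q_i=\sigma'_{si},\quad g=g'=0&\qquad\text{at }y=(1,\kappa'_s).
\end{align*}

Indeed, the homogeneous systems have full column rank by Lemma \ref{zeros}. So unsolvability is an open condition, and we may take $(\kappa_s,\kappa'_s)=(0,-1)$. At $x=(1,0)$ we have $-6p_1+p_2+3p_3+6p_4=2f+f'$, while the same combination of the $\sigma_{si}$ equals $5/2$. At $y=(1,-1)$ the equations $g=g'=0$ give
$$q_1=4(v+w),\qquad q_3=2v'-4v-4w,\qquad q_4=-2v'-12v-4w .$$
These vanish only for $h=0$, and then $q_2\ne1$. This proves the Claim.

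\medskip
Multiplying \eqref{dir} by $e_s$ and summing over $s$, we find that the vector
$$\dot P_i=x_0\sum_s\sigma_{si}e_s,\quad \dot Q_i=y_0\sum_s\sigma'_{si}e_s\quad(i\le4),\qquad \dot P_{4+s}=\alpha^s,\quad \dot Q_{4+s}=\beta^s$$
lies in the kernel of $d\Pi$. By step I it is the velocity of an arc $(P(\varepsilon),Q(\varepsilon))$ in $\cA^{4+d}\times\cB^{4+d}$ along which $\Pi$ is constant. By \eqref{gam}, the collections $A(\varepsilon)=A(1,P(\varepsilon),Q(\varepsilon))$ satisfy $(E_2)$.

\medskip\noindent\textbf{III.} We prove $(E_1)$ for small $\varepsilon\ne0$. Suppose it fails. Then there are nonzero $\varepsilon_n\to0$ and unit vectors $o_n\in V$, $h_n\in U^*$ such that the forms of $A(\varepsilon_n)$ vanish at $(o_n,h_n)$. We may assume that $(o_n,h_n)$ tends to a common zero $(o,h)$ of the forms of $A(0)$. Write $o=(x,y)$. By Corollary \ref{eleven} the first eleven coordinates of $h$ vanish. So $e_s(h)\ne0$ for some $s$, and then $o\in L_s$. As the lines are disjoint, all other $e_{s'}(h)$ are zero.

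Let $h_n^\circ$ consist of the first eleven coordinates of $h_n$. The $24$ forms of $A_{11}$ differ by $O(\varepsilon_n)$ from the corresponding forms of $A(\varepsilon_n)$, so their values at $(o_n,h^\circ_n)$ are $O(\varepsilon_n)$. Corollary \ref{eleven} and compactness give $h_n^\circ=O(\varepsilon_n)$. Passing to a subsequence, let $h_n^\circ/\varepsilon_n\to\tilde h$. Divide these $24$ equations by $\varepsilon_n$ and take the limit. We find that at $(o,\tilde h)$ the four blocks vanish and
$$p_i=-x_0\,e_s(h)\,\sigma_{si},\qquad q_i=-y_0\,e_s(h)\,\sigma'_{si}\qquad(i\le4).$$

If $x=0$, then $y_0\ne0$ and $R^4$ gives $g=g'=0$. After rescaling $\tilde h$, this contradicts the Claim.

If $x\ne0$, then $x_0\ne0$. The first three equations of $R^1$ give
$$y_0a=x_0f,\qquad y_0a'=(\kappa_s-\kappa_s')x_0f,\qquad f'=(\kappa_s+\kappa'_s)f .$$
The fourth then becomes $(\kappa_s^2+\kappa_s'^2)f=0$. Near $(0,-1)$ this forces $f=f'=0$, which again contradicts the Claim.
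\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{sub} and \ref{arc} there are $P\in\cA^{4+d}$ and $Q\in\cB^{4+d}$ such that $A=A(1,P,Q)$ lies in $I$ and $\Pi$ is a submersion at $(P,Q)$. By Lemma \ref{obs}, $S$ is a nonzero obstruction for $A$. So $E=\pi(A)$ has $H^2(S^2E)\ne0$. We now give two arcs in $I$ through $A$.

For the first, let $t$ vary. As $\Pi$ is a submersion, the equation $4\Pi(P(t),Q(t))=\theta_{\tau_4(t)}(\bg,\bff)$ has a holomorphic solution which equals $(P,Q)$ at $t=1$. By \eqref{gam}, $A(t,P(t),Q(t))\in I$ for $t$ near $1$. Along this arc the block $R^2$ has velocity $(0,0,y_1b,0)$.

For the second, keep $t=1$. Replace $R^3$ by $R_{\tau_3}(\bb,\bc+\delta\ba)$ and leave all other forms unchanged. By Lemma \ref{link} and \eqref{alt} this changes $\gamma$ by $\delta\,\theta_{\tau_3}(\ba,\ba)=0$. So we get an arc in $I$, along which only $R^3$ moves, with velocity $R_{\tau_3}(0,\ba)$.

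For these two arcs the number in Lemma \ref{crit} is
$$S\big(\langle(0,0,y_1b,0),R_{\tau_3}(0,\ba)\rangle\big)=S\big(y_1b\,(-y_0a'-y_1a)\big)=S(y_0y_1a'b)+S(y_1^2ab)=4 .$$
Hence $E$ is a singular point of $\MI(k)_{\rm red}$.
\end{proof}

\section{The proof of Theorem 0.2}

Let $k\le7$ and $E=\pi(A)$, and let $S$ now be any nonzero obstruction for $A$. Let $N\subset\cR_1$ be the span of the forms of $A$, so $\dim N=2k+2$. Let $\Sigma\subset\PP(\cR_1)$ be the Segre variety of decomposable forms. By [KO, Lemma 1.3 and Corollary 1.4], $\Sigma\cap\PP(N)$ projects bijectively onto $W(E)$. So we have to bound its dimension from below.

The radical $K$ of the skew form $(F,G)\mapsto S(FG)$ on $\cR_1$ contains $N$. Thus $M=\cR_1/K$ is a symplectic space of some dimension $2m$, with $2\le2m\le2k-2$. For $z\in U$ let $B_z:V^*\to M$ be the map $\ell\mapsto\ell z$. Its image is isotropic because $zz=0$, and these images span $M$. For any form $F$, the tensor $S(F\,\cdot)\in V\otimes U^*$ is killed by $N$. So by $(E_1)$,
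\begin{equation}\label{dec}
S(F\,\cdot)\ \text{is never a nonzero decomposable tensor.}
\end{equation}

\medskip\noindent\textbf{I.} We show that $m\ge3$. Otherwise the $B_z$ form a linear space of maps of rank at most $m\le2$. Such a space either has subspaces $V'\subset V^*$ and $M'\subset M$ with $\operatorname{codim}V'+\dim M'=m$ and $B_z(V')\subset M'$ for all $z$, or else $m=2$ and it is the space of skew $3\times3$ matrices bordered by zeros [EH]. Since the images span $M$, the second alternative is excluded, and $V'\ne V^*$.

If $\dim V'=3$, take $F\notin K$ orthogonal to $M'$. Then $S(F\,\cdot)$ is nonzero and vanishes on $V'\otimes U$, contrary to \eqref{dec}.

If $\dim V'=2$, then $V'U\subset K$. Choose $\ell$ with $\ell U\not\subset K$. The map $z\mapsto S(\ell z\,\cdot)\in V'^\perp\otimes U^*$ is a nonzero pair of skew $k\times k$ matrices. By [KO, Lemma 2.1], any such pair takes a nonzero decomposable value. This again contradicts \eqref{dec}.

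\medskip\noindent\textbf{II.} Let $\Delta\subset\PP(U)$ be the locus where $B_z$ is not injective. We show that $\dim\Delta\ge k+5-2m$. If $m=3$, then $\Delta=\PP(U)$. Let $m\ge4$. Since $k\le7$, we have $2m-6\le2k-8\le k-1$. On a linear subspace $\PP^{2m-6}$ disjoint from $\Delta$, the maps $B_z$ and their transposes would form a monad
$$\OO(-1)^4\longrightarrow\OO^{2m}\longrightarrow\OO(1)^4 .$$
Its cohomology would be a bundle of rank $2m-8$ with Chern polynomial $(1-t^2)^{-4}$. Then $c_{2m-6}\ne0$, which is impossible. So $\Delta$ meets every linear $\PP^{2m-6}$, and the bound follows.

\medskip\noindent\textbf{III.} The variety $\Sigma\cap\PP(K)$ maps onto $\Delta$, and $N$ has codimension $2k-2-2m$ in $K$. Therefore $\Sigma\cap\PP(N)$ is nonempty, of dimension at least
$$(k+5-2m)-(2k-2-2m)=7-k .$$
The last sentence of Theorem \ref{small} follows, because $\MI(k)$ is regular of dimension $8k-3$ wherever $H^2(S^2E)=0$.\qed

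\begin{thebibliography}{ADHM}
\bibitem[ADHM]{ADHM} M. F. Atiyah, V. G. Drinfeld, N. J. Hitchin, Yu. I. Manin, \emph{Construction of instantons}, Phys. Lett. A 65 (1978), 185--187.
\bibitem[AO]{AO} V. Ancona, G. Ottaviani, \emph{On singularities of $M_{\PP^3}(c_1,c_2)$}, Internat. J. Math. 9 (1998), 407--419.
\bibitem[BA]{BA} P. J. Braam, D. M. Austin, \emph{Boundary values of hyperbolic monopoles}, Nonlinearity 3 (1990), 809--823.
\bibitem[BH]{BH} W. Barth, K. Hulek, \emph{Monads and moduli of vector bundles}, Manuscripta Math. 25 (1978), 323--347.
\bibitem[CTT]{CTT} I. Coand\u a, A. Tikhomirov, G. Trautmann, \emph{Irreducibility and smoothness of the moduli space of mathematical $5$-instantons over $\PP_3$}, Internat. J. Math. 14 (2003), 1--45.
\bibitem[EH]{EH} D. Eisenbud, J. Harris, \emph{Vector spaces of matrices of low rank}, Adv. Math. 70 (1988), 135--155.
\bibitem[ES]{ES} G. Ellingsrud, S. A. Str\o mme, \emph{Stable rank-$2$ vector bundles on $\PP^3$ with $c_1=0$ and $c_2=3$}, Math. Ann. 255 (1981), 123--135.
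\bibitem[H]{H} R. Hartshorne, \emph{Stable vector bundles of rank $2$ on $\PP^3$}, Math. Ann. 238 (1978), 229--280.
\bibitem[JMT]{JMT} M. Jardim, D. Markushevich, A. S. Tikhomirov, \emph{New divisors in the boundary of the instanton moduli space}, Mosc. Math. J. 18 (2018), 117--148.
\bibitem[JV]{JV} M. Jardim, M. Verbitsky, \emph{Trihyperk\"ahler reduction and instanton bundles on $\C\PP^3$}, Compos. Math. 150 (2014), 1836--1868. Numbering as in arXiv:1103.4431.
\bibitem[KO]{KO} P. I. Katsylo, G. Ottaviani, \emph{Regularity of the moduli space of instanton bundles $\MI(5)$}, Transform. Groups 8 (2003), 147--158. Numbering as in arXiv:math/9911184.
\bibitem[LeP]{LeP} J. Le Potier, \emph{Sur l'espace de modules des fibr\'es de Yang et Mills}, Math\'ematique et physique, Progr. Math. 37, Birkh\"auser, 1983, 65--137.
\bibitem[NT]{NT} T. N\"u{\ss}ler, G. Trautmann, \emph{Multiple Koszul structures on lines and instanton bundles}, Internat. J. Math. 5 (1994), 373--388.
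\end{thebibliography}

\end{document}
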